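\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\Syl}{\operatorname{Syl}}
\newcommand{\Br}{\operatorname{Br}}
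\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\let\la=\lambda
\let\si=\sigma

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}

\begin{document}

\title[The Alperin--McKay--Navarro conjecture for $p=2$]
{The Alperin--McKay--Navarro conjecture\\ for the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Alperin--McKay--Navarro conjecture for all $2$-blocks of all finite
groups, by verifying the inductive condition in Chen's reduction theorem for every
finite simple group. As a consequence, the continuity of $2$-rationality holds in
every $2$-block, and the values of the height zero characters determine the
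exponent of the abelianized defect group.
\end{abstract}

\keywords{Height zero characters, Galois automorphisms, $2$-blocks, $p$-rationality}
\subjclass[2020]{20C15, 20C20, 20C33}

\maketitle

\section{Introduction}

For a prime $p$, let $\cH$ be the group of those automorphisms of
$\QQ^{\mathrm{ab}}$ that act on the roots of unity of order prime to $p$ as an
integral power of $\xi\mapsto\xi^p$. If $B$ is a $p$-block of a finite group, we
write $\Irr_0(B)$ for its set of height zero characters and $\cH_B$ for its
stabilizer in $\cH$. The \emph{$p$-rationality level} of a character is the
exponent of $p$ in its conductor. Most of what is expected about the levels of
height zero characters is predicted by the following conjecture, which Navarro
\cite[Conj.~B]{Nav04} stated in terms of fixed points of elements of $\cH$.

\begin{conj}[Alperin--McKay--Navarro]\label{conj:AMN}
Let $B$ be a $p$-block of a finite group $G$ with defect group $D$, and let $b$ be
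its Brauer correspondent in $N_G(D)$. Then there is an $\cH_B$-equivariant
bijection $\Irr_0(B)\to\Irr_0(b)$.
\end{conj}

Malle, Mart\'inez and Vallejo \cite{MMV} gave evidence for the case of principal
$2$-blocks by proving one of its consequences, the continuity of $2$-rationality
suggested by Hung \cite{Hun24}. Our main result is the conjecture itself, for all
$2$-blocks.

\begin{thmA}
Conjecture~\ref{conj:AMN} is true for every $2$-block of every finite group.
\end{thmA}

Conjecture~\ref{conj:AMN} was known for $p$-solvable groups \cite{Tur13}, for
alternating groups \cite{BN21}, and for cyclic and Klein four defect groups
\cite{Nav04,Hua23}. At the prime $2$, Ruhstorfer \cite{Ruh25} proved the version
without Galois action, and Ruhstorfer and Schaeffer Fry \cite{RSF25} proved the
version for odd-degree characters without blocks. Theorem~A refines both theorems,
and we use both.

One consequence is that \cite[Thm~A]{MMV}, and the determination of the exponent
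of $P/P'$ for a Sylow $2$-subgroup $P$ completed in \cite{Mal19}, extend to
arbitrary blocks.

\begin{corB}
Let $B$ be a $2$-block with defect group $D$ and Brauer correspondent $b$. Then
$\Irr_0(B)$ and $\Irr_0(b)$ contain equally many characters of each
$2$-rationality level. The levels that occur are $0$ and the integers
$\beta\ge2$ with $2^\beta\le\exp(D/D')$.
\end{corB}

Our proof rests on the recent preprint \cite{Che26}, in which Chen reduces
Conjecture~\ref{conj:AMN} to a condition on simple groups. Besides an equivariant
bijection, this condition asks for control of the extensions of characters to
groups of automorphisms, of the Galois action on these extensions, and of their
blocks. We obtain this control without computing any extension. For automorphisms
of $p$-power order, we show in Theorem~\ref{thm:ppart} that it follows from the
equality of a determinant-like invariant with values in the dual of the focal
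quotient of $D$. This holds for all primes and does not use the classification.
For automorphisms of odd order of groups of Lie type, we use complex conjugation
twisted by the Chevalley involution to single out characters, extensions and
blocks. This adapts the familiar uniqueness of real extensions in odd index, which
is used for unipotent blocks in \cite{RSF26}. The bijections come from Levi
subgroups, by \cite{BDR17} and, for isolated blocks, by a comparison of Jordan
decompositions in the spirit of \cite{Ruh25}.

In Section~\ref{sec:links} we recast the inductive condition, and in
Section~\ref{sec:ppart} we deal with automorphisms of $p$-power order.
Section~\ref{sec:small} treats two kinds of small blocks, and
Section~\ref{sec:lie} the groups of Lie type in odd characteristic. The remaining
simple groups, Theorem~A and Corollary~B are the subject of
Section~\ref{sec:final}.

\section{On the inductive condition}\label{sec:links}

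Here we put the inductive condition into a form that can be checked separately on
a Sylow $p$-subgroup and on a Hall $p'$-subgroup of the outer automorphism group.

Let $K$ be obtained from the $p$-adic numbers by adjoining a root of unity of
sufficiently divisible order, let $\cO$ be its valuation ring and $k=\cO/\fp$ its
residue field. The group $\cH$ acts on $K$. We identify blocks with their
idempotents and write $\Lin(G)$ for the group of linear characters of $G$.
Throughout, $B$ is a block of $G$ with maximal Brauer pair $(D,e)$, we set
$N=N_G(D)$, and $b$ is the Brauer correspondent of $B$ in $N$. The canonical
character of $e$ is denoted by $\theta\in\Irr(DC_G(D)/D)$. Outer automorphisms act
on characters $\psi$ of $N$ through their action on $G$-classes of pairs $(D,\psi)$.

We refer to \cite[\S1]{Che26} for the inductive condition, called iAMN, and for the
relations $\ge_c$ and $\ge_b$ between $\cH$-triples. What we need from the
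definitions is recalled in the proof of Lemma~\ref{lem:iAMN}.

\begin{thm}[Chen]\label{thm:chen}
Let $Y\unlhd A$ be finite groups and let $D\le Y$ be a $p$-subgroup. Assume that all
non-abelian simple groups of order at most $|Y:Z(Y)|$ satisfy iAMN for $p$. Then
there is an $N_A(D)\times\cH$-equivariant bijection from the height zero characters
in the blocks of $Y$ with defect group $D$ to those in their Brauer correspondents.
It respects Brauer correspondence, and corresponding $\cH$-triples are related by
$\ge_b$.
\end{thm}

This is \cite[Thm~A]{Che26}, where iAMN is assumed for all simple groups. The proof
there is an induction on $|Y:Z(Y)|$ which invokes iAMN only for components of $Y$,
so it gives the form above.

\begin{thm}\label{thm:known}
Let $p=2$.
\begin{enumerate}[\rm(a)]
\item For every block $B$ of a finite group $G$ there is an
 $\Out(G)_B$-equivariant bijection $\Irr_0(B)\to\Irr_0(b)$.
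\item Every non-abelian simple group satisfies the inductive Galois--McKay
 condition of \cite[Def.~3.1]{NSV20}.
\end{enumerate}
\end{thm}

\begin{proof}
Part (a) follows from \cite{Ruh25} and \cite[Thm~B]{NS14}. Part (b) is proved in
\cite{RSF25}.
\end{proof}

\begin{lem}\label{lem:twist}
Under the hypothesis of Theorem~\ref{thm:chen}, there is a bijection between the
same sets which respects Brauer correspondence and is equivariant under
$\Lin(Y)\rtimes(\Aut(Y)_D\times\cH)$.
\end{lem}

\begin{proof}
Let $C$ be the group of $|Y|$th roots of unity and $\omega$ its natural character.
Apply Theorem~\ref{thm:chen} to $Y\times C$ inside its holomorph. The bijection
preserves central characters, so it restricts to the characters over $\omega$. On
these, multiplication by $\nu\in\Lin(Y)$ is induced by the automorphism
$(y,c)\mapsto(y,\nu(y)c)$. The effect of $\si\in\cH$ on $\omega$ is undone by an
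automorphism of $C$.
\end{proof}

Let $\chi\in\Irr_0(B)$ and $\psi\in\Irr_0(b)$ lie over the same character of
$Z(G)$, and let them be afforded by $V$ and $W$. Let $J\le\Out(G)$ fix both, and
let $\tilde J$ be its preimage in $\Aut(G)_D$. For $a\in\tilde J$, an
\emph{$a$-intertwiner} is a $T\in\GL(V\otimes W^*)$ with
$T(g,n)T^{-1}=(a(g),a(n))$ for all $(g,n)\in G\times N$. A \emph{link on $J$} is a
homomorphism $\xi:\tilde J\to\GL(V\otimes W^*)$ such that each $\xi(a)$ is an
$a$-intertwiner and conjugation $c_n$ by $n\in N$ is sent to $(n,n)$. The pairs
$(a,T)$, modulo the pairs $(c_n,(n,n))$, form a central extension $\cU_J$ of $J$ by
$K^\times$. Links on $J$ correspond to retractions $\cU_J\to K^\times$.

Suppose that $\chi$ and $\psi$ have the same stabilizer $\Gamma$ in
$\Out(G)\times\cH$, and set $\Gamma_0=\Gamma\cap\Out(G)$. Then $\Gamma$ permutes the
links on subgroups of $\Gamma_0$. We call a link \emph{stable} if its stabilizer
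supplements $\Gamma_0$ in $\Gamma$. A stable link on $\Gamma_0$ is
$\Gamma$-invariant.

For the rest of this section $G$ is the universal covering group of a non-abelian
simple group $S$. The following definitions are to be read in
$\bar G=G/(Z(G)\cap\ker\chi)$, which has the same links; we omit the bars. Let
$R\le\Gamma_0$ consist of the classes of automorphisms that are inner on $\cO GB$.
This is Dade's ramification group \cite{Dad73}, and each of its elements has a
representative $a$ that centralizes $D$. Let $a$ act as conjugation by
$u\in(\cO GB)^\times$, and let $u'$ be the part of $u$ supported on $C_G(D)$. Then
$u'n=a(n)u'$ for $n\in N$, and $u'b$ is a unit because $u'$ lifts $\Br_D(u)$. So
$u\otimes(u'^{-1})^{\mathsf t}$ is an $a$-intertwiner. As
$\omega_B=\omega_b\circ\Br_D$, it is independent of $u$ and multiplicative in $a$
up to factors in $1+\fp$. Division by it defines a $\Gamma$-equivariant
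homomorphism
$$\kappa:\cU_R\longrightarrow K^\times/(1+\fp).$$
A link on $J$ is a \emph{block link} if its retraction induces $\kappa$ on
$\cU_{R\cap J}$. In general the two differ by a homomorphism
$R\cap J\to k^\times$, so every link is a block link when $R\cap J$ is a $p$-group.

We say that $B$ is \emph{good} if there is an
$(\Out(G)\times\cH)_B$-equivariant bijection $\Irr_0(B)\to\Irr_0(b)$, preserving
central characters, such that each pair of corresponding characters has a stable
block link on $\Gamma_0$. Blocks with central defect group are trivially good.

\begin{lem}\label{lem:iAMN}
The relation $\ge_c$ for $\chi$ and $\psi$, with respect to $\Aut(G)_D$, is
equivalent to the existence of a stable link on $\Gamma_0$. If all blocks of $G$
are good, then $S$ satisfies iAMN.
\end{lem}

\begin{proof}
Let $G\unlhd A$ with $A_\chi$ inducing $\Gamma_0$. The relation $\ge_c$ asks for
projective representations $\cP$ of $A_\chi$ and $\cP'$ of $N_A(D)_\psi$,
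associated with $\chi$ and $\psi$, which have the same factor set of finite order,
the same scalars on $C_A(G)$, and which are changed by the same scalar functions
under $\Gamma$. The formula
$\xi(c_h)=\cP(h)\otimes(\cP'(h)^{-1})^{\mathsf t}$ turns these three conditions into
the statements that $\xi$ is multiplicative, well defined and invariant. It
determines $\cP'$ from $\xi$ and $\cP$. This proves the first claim.

For iAMN we take $N$ as the local subgroup. We must then check $\ge_b$ in $\bar G$,
and again we omit the bars. The additional requirement is that for
$G\le H\le A_\chi$, the characters $\eta$ and $\eta'$ afforded by $\cQ\otimes\cP$
and $\cQ\otimes\cP'$ lie in blocks related by induction from $N_H(D)$. Here $\cQ$
is any irreducible projective representation of $H/G$ with the inverse factor set.
That is, we need $\omega_\eta(z)\equiv\omega_{\eta'}(z')$ for $z\in Z(\cO H)$,
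where $z'$ is the part of $z$ supported on $C_H(D)$. Write $z=\sum z_x$ with
$z_x\in\cO Gx$. It suffices to show that the scalars $\cP(z_x)$ and $\cP'(z_x')$
are congruent. If $z_xB$ is a unit of $\cO HB$, then $x$ induces an element of $R$,
and the congruence is the definition of a block link. If it is not, then a power of
$z_xB$ lies in the radical of $Z(\cO GB)$, and both scalars lie in $\fp$.
\end{proof}

Since $\Out(G)$ is solvable, $\Gamma_0$ has Hall subgroups. We name the following
condition on the pair $(\chi,\psi)$.
\begin{enumerate}
\item[(H)] \emph{Some Hall $p'$-subgroup of $\Gamma_0$ carries a stable block link.}
\end{enumerate}

\begin{lem}\label{lem:glue}
If {\rm(H)} holds and a Sylow $p$-subgroup of $\Gamma_0$ carries a stable link, then
$\Gamma_0$ carries a stable block link.
\end{lem}

\begin{proof}
Let $m_1,m_2$ be the indices of the two subgroups, and let
$r_1,r_2:\cU_{\Gamma_0}\to K^\times$ be the transfers of the two retractions. They
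are $\Gamma$-equivariant by stability, and $r_i$ is the $m_i$th power map on
$K^\times$. Both links are block links and $\cU_R$ is normal, so by Mackey's formula
$r_i$ induces $\kappa^{m_i}$ on $\cU_R$. Take $r_1^{n_1}r_2^{n_2}$, where
$m_1n_1+m_2n_2=1$.
\end{proof}

Parts (b) and (c) of the next lemma belong to Dade's theory \cite{Dad73}.

\begin{lem}\label{lem:H}
\begin{enumerate}[\rm(a)]
\item Condition {\rm(H)} holds if $\Gamma_0/R$ is a $p$-group. It also holds if
 $\kappa$ extends to a $\Gamma$-equivariant homomorphism on $\cU_{\Gamma_0}$.
\item Let $G\unlhd H$ with $H/G$ an abelian $p'$-group. Suppose that a link is given
 by the action of $N_H(D)$ through extensions $\hat\chi$ and $\hat\psi$ of $\chi$ and
 $\psi$. If these lie in Brauer corresponding blocks modulo $Z(G)\cap\ker\chi$, then
 it is a block link.
\item Let $a\in\Aut(G)$ have order prime to $p$, centralize $D$ and fix $e$. If
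 $\theta$ has an $a$-invariant extension to $N_G(D,e)$, then $a$ is inner on
 $\cO GB$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) As $1+\fp$ is a pro-$p$ group, over a Hall $p'$-subgroup the given homomorphism
lifts uniquely to a retraction. This is stable by the Frattini argument.

(b) We work in $\bar G$. Let $x\in H$ induce an element of $R$. Then $\cO GBx$
contains a unit $z$ centralizing $G$, and it acts as a scalar in $\hat\chi$.
Averaging over $H/G$ does not change this scalar, so we may take $z\in Z(\cO H)$.
Then $\omega_{\hat\chi}(z)\equiv\omega_{\hat\psi}(z')$, as required.

(c) Let $H=G\rtimes\langle a\rangle$. The character $\theta$ extends to $N_H(D,e)$,
so its extensions to $DC_H(D)$ are pairwise non-conjugate in $N_H(D)$. Hence the
blocks $B_\zeta$ of $H$ covering $B$ are permuted regularly by the characters
$\zeta$ of $H/G$. Now $\sum_\zeta\zeta(a)^{-1}B_\zeta$ is a central unit of $\cO HB$
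lying in $\cO Ga$.
\end{proof}

\begin{lem}\label{lem:max}
Let $p=2$ and $P\in\Syl_2(G)$, and assume that the simple groups smaller than $S$
satisfy iAMN. Then there is an $\Out(G)\times\cH$-equivariant bijection
$\Irr_{2'}(G)\to\Irr_{2'}(N_G(P))$ such that each pair has a stable link on
$\Gamma_0$.
\end{lem}

\begin{proof}
Theorem~\ref{thm:known}(b) gives an equivariant bijection satisfying $\ge_c$ onto
$\Irr_{2'}(Y)$, for some $\Aut(G)_P$-stable subgroup $N_G(P)\le Y<G$. Apply
Theorem~\ref{thm:chen} to $Y$ and use the transitivity of $\ge_c$.
\end{proof}

\section{On automorphisms of $p$-power order}\label{sec:ppart}

In this section $G$ is any finite group and $p$ is any prime. We construct
canonical links on $p$-subgroups.

Let $\cF$ be the fusion system of $B$ on $(D,e)$, and let $X=X_B$ be the group of
$\cF$-stable linear characters of $D$. It acts on $\Irr_0(B)$ and on $\Irr_0(b)$,
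preserving degrees, by the $*$-construction of Brou\'e and Puig \cite{BP80a}.
Recall that $\mu*\chi$ is obtained by multiplying the generalized decomposition
numbers of $\chi$ at each Brauer element $(u,e_u)\in(D,e)$ by $\mu(u)$. The action
is free, as Robinson observed \cite{Rob08}. If $\nu\in\Lin(G)$ has $p$-power order,
then $\nu_D\in X$ and $\nu_D*\chi=\nu\chi$.

Let $\Lambda$ be the group of linear characters of $G$ of order prime to $p$. It
acts on the algebra $\cO G$ by $g\mapsto\zeta(g)g$. Let $\Pi$ be the stabilizer of
$(D,e)$ in $\Lambda\rtimes\Aut(G)$. The map $\Br_D$ sends $(\cO G)^\Pi$ into
$Z(kC_G(D))$. So there is a primitive idempotent $f$ of $(\cO G)^\Pi$ with $f=feB$
and $\Br_D(f)=\Br_D(e)$, and it is unique up to conjugacy. With $N_G(D,e)$ in place
of $\Pi$, this idempotent appears in \cite{ALR01}.

\begin{lem}\label{lem:f}
Let $\chi\in\Irr_0(B)$. There is a character $w_\chi$ of $D$, of degree prime to
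$p$, such that $\chi(uf)=\theta(1)w_\chi(u)$ for $u\in D$. Moreover
$w_{\mu*\chi}=\mu w_\chi$ for $\mu\in X$.
\end{lem}

\begin{proof}
The space $fV$ is a $DC_G(D)$-module in the block $e$, which gives $w_\chi$. Set
$N_e=N_G(D,e)$. As $e$ is a block of $N_e$ with defect group $D$, the idempotent
$f=fe$ is a relative trace from $D$ to $N_e$. Hence $\Br_D(\Tr_{N_e}^Gf)=\Br_D(b)$,
and so $|G:N_e|\chi(f)/\chi(1)$ is a unit of $\cO$. Thus
$\chi(f)_p=|N_e:D|_p=\theta(1)_p$.

The value $\chi(uf)$ is a linear combination, with coefficients independent of
$\chi$, of the generalized decomposition numbers at $u$ in those blocks of $C_G(u)$
that do not annihilate $\Br_{\langle u\rangle}(f)$; see \cite[\S43]{The95}. So it
remains to see that $e_u$ is the only such block. Since $\Lambda$ is a $p'$-group,
$\cO G$ is a $p$-permutation $\Pi$-algebra. Let $P_\gamma$ be a defect pointed
group of $f$. Every local pointed group on $f$ has a $\Pi$-conjugate contained in
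$P_\gamma$ \cite[\S18]{The95}. In particular $P$ contains the image of $D$, which is
normal in $\Pi$. The local pointed groups contained in $P_\gamma$ belong to the
subpairs of a single Brauer pair on $P$ \cite[\S1]{BP80a}, and its subpair at $D$ is
$(D,e)$ by the choice of $f$. Since $\Pi$ permutes the subpairs of $(D,e)$, the
claim follows.
\end{proof}

For $\psi\in\Irr_0(b)$ we define $w_\psi$ by $\psi(ue)=\theta(1)w_\psi(u)$. It has
the same two properties.

For $Q\le D$ and $\phi\in\Hom_\cF(Q,D)$, consider the endomorphism
$\la\mapsto\tr_Q^D(\la\circ\phi)$ of $\Lin(D)$, and give it degree $|D:Q|$. An
\emph{$\cF$-transfer} is a $\mathbb Z_p$-linear combination of such maps of total
degree $1$. Every $\cF$-transfer is the identity on $X$. The characteristic
idempotent of $\cF$ \cite{Rag06} provides an $\cF$-transfer $t$ with image $X$ such
that $t\circ t'=t$ for every $\cF$-transfer $t'$. Consequently
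\begin{equation}\label{eq:t}
t'(\la)\in X\quad\Longrightarrow\quad t'(\la)=t(\la).
\end{equation}
In particular $t$ is unique, so it commutes with the automorphisms of $\cF$.

Now let $G\unlhd\hat G$ with $\hat G/G$ a $p$-group and $B$ invariant. Let
$(\hat D,\hat e)\ge(D,e)$ be a maximal Brauer pair of the $\hat G$-algebra $kGB$.
Then $\hat G=G\hat D$ and $\hat D\cap G=D$. The associated fusion system $\hat\cF$ on
$\hat D$ is saturated \cite[\S3]{KS08}; let $\hat t$ be the corresponding map. Set
$C=O_p(C_{\hat G}(G))$, so that $C\le\hat D$ and $C_{\hat G}(G)=C\times Z(G)_{p'}$.

\begin{lem}\label{lem:t}
For $\la\in\Lin(\hat D)$ we have $\hat t(\la)_D=t(\la_D)$ and $\hat t(\la)_C=\la_C$.
\end{lem}

\begin{proof}
Since $\hat G=G\hat D$, an $\hat\cF$-morphism between subgroups of $D$ is an
$\cF$-morphism followed by a conjugation in $\hat D$. The latter fixes $\la_D$. By
Mackey's formula, $\hat t(\la)_D$ is therefore the image of $\la_D$ under an
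$\cF$-transfer. It lies in $X$, so \eqref{eq:t} applies. On subgroups of $C$ all
$\hat\cF$-morphisms are conjugations in $\hat D$, and Mackey's formula gives the
second claim.
\end{proof}

If $w$ is a character of a $p$-group of degree prime to $p$, let $\delta(w)$ be the
unique linear character with $\delta(w)^{w(1)}=\det w$. We define
$$\la_\chi=t(\delta(w_\chi))\in X,\qquad \la_\psi=t(\delta(w_\psi))\in X .$$

\begin{thm}\label{thm:ppart}
\begin{enumerate}[\rm(a)]
\item The maps $\chi\mapsto\la_\chi$ and $\psi\mapsto\la_\psi$ commute with $X$ and
 with the stabilizer of $(D,e)$ in $\Lambda\rtimes(\Aut(G)\times\cH)$. On $Z(G)_p$,
 the characters $\la_\chi$ and $\la_\psi$ are the central characters of $\chi$ and
 $\psi$.
\item Suppose that $\la_\chi=\la_\psi$. Then every $p$-subgroup $J\le\Out(G)$ fixing
 $\chi$ and $\psi$ carries a canonical link. Its formation commutes with
 $\Aut(G)\times\cH$, and with multiplying $\chi$ and $\psi$ by a $J$-invariant
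 character in $\Lambda$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:f}, the uniqueness of $f$ and $t$, and
Lemma~\ref{lem:t} with $\hat G=G$.

For (b), let $Q$ be a Sylow $p$-subgroup of the preimage of $J$ in
$\Aut(G)_{(D,e)}$. Choose a $p$-group $P$ mapping onto $Q$ such that $\chi$ extends
to $\hat\chi$ on $\hat G=G\rtimes P$ and $\psi$ extends to $\hat\psi$ on
$N\rtimes P$. A representation group of $Q$ will do. Take $(\hat D,\hat e)$ as above.

The block $e$ of $\hat DC_G(D)$ has defect group $\hat D$, and it is nilpotent
because it covers a nilpotent block in $p$-power index \cite{Cab87}. The character
$\theta$ has defect zero modulo $D$, so it extends to a character $\hat\theta$ of
this block, necessarily of height zero. As $\hat D$ fixes $f$, both $fV$ and $eW$
are modules in this block. By \cite{BP80b} their characters are
$\hat w_\chi*\hat\theta$ and $\hat w_\psi*\hat\theta$ for unique characters
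$\hat w_\chi$ and $\hat w_\psi$ of $\hat D$. If $u\in\hat D$ centralizes $C_G(D)$,
then there is only one Brauer element at $u$, so
$(\hat w*\hat\theta)(u)=\hat w(u)\hat\theta(u)$. This applies to $u\in DC$. Hence
$\hat w_\chi$ and $\hat w_\psi$ extend $w_\chi$ and $w_\psi$, and $C$ acts on
$V\otimes W^*$ by the restriction of
$$\hat\la=\delta(\hat w_\chi)\,\delta(\hat w_\psi)^{-1}.$$
Another choice of $\hat\theta$ multiplies $\hat w_\chi$ and $\hat w_\psi$ by the same
linear character, and so leaves $\hat\la$ unchanged.

By Lemma~\ref{lem:t} we have $\hat t(\hat\la)_D=\la_\chi\la_\psi^{-1}=1$, so
$\hat t(\hat\la)\in\Lin(\hat G/G)$. Multiplying $\hat\chi$ by
$\nu\in\Lin(\hat G/G)$ multiplies $\hat t(\hat\la)$ by $\nu$. Thus we can arrange
that $\hat t(\hat\la)=1$, and this determines $(\hat\chi,\hat\psi)$ up to a
simultaneous twist. It therefore determines the action of $N\rtimes P$ on
$V\otimes W^*$. The group $C$ acts trivially by Lemma~\ref{lem:t}, and $Z(G)_{p'}$
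acts trivially because $b^G=B$. So we have a link on $J$.

The possible choices of $e$, of $Q$ and of $(\hat D,\hat e)$ are conjugate under
$N$, $N_G(D,e)$ and $N_{\hat G}(D,e)$ respectively. Two choices of $P$ are quotients
of their fibre product over $Q$, and $\hat t$ commutes with inflation by
\eqref{eq:t}. Hence the link is independent of all choices. The last assertion
follows by transport of structure, after extending a $J$-invariant
$\zeta\in\Lambda$ to $\hat G$ trivially on $P$.
\end{proof}

We call $B$ \emph{matched} if there is a bijection
$\Irr_0(B)/X\to\Irr_0(b)/X$ that commutes with $(\Out(G)\times\cH)_B$. By
Theorem~\ref{thm:ppart}(a), a bijection of $X$-orbits lifts uniquely to a bijection
$\chi\mapsto\psi$ with $\la_\chi=\la_\psi$, and the lift has the same equivariance.
We call the lift \emph{normalized}.

\begin{cor}\label{cor:matched}
\begin{enumerate}[\rm(a)]
\item If $Z\le Z(G)$ is a characteristic $p$-subgroup and the block of $G/Z$
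 dominated by $B$ is matched, then $B$ is matched.
\item Let $G$ be the universal covering group of a simple group. If $B$ is matched
 and the pairs of the normalized bijection satisfy {\rm(H)}, then $B$ is good.
\end{enumerate}
\end{cor}

\begin{proof}
(a) Each $X$-orbit contains a character with invariant $1$, and $Z$ lies in its
kernel. The members of the orbit that are trivial on $Z$ form one orbit under
$\{\mu\in X\mid\mu_Z=1\}$, which is the group $X$ of the dominated block. So the
sets of orbits are the same for both blocks.

(b) The canonical link on a Sylow $p$-subgroup of $\Gamma_0$ is stable by the
Frattini argument. Apply Lemma~\ref{lem:glue}.
\end{proof}

\section{On nilpotent and dihedral blocks}\label{sec:small}

From now on $p=2$. The two lemmas below will cover most of the blocks that escape
our general argument for groups of Lie type.

\begin{lem}\label{lem:nil}
A nilpotent block with abelian defect group of the universal covering group of a
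simple group is good.
\end{lem}

\begin{proof}
There is one $X$-orbit on each side, so $B$ is matched. To prove (H) we pass to
$\bar G$ and extend $\kappa$. The reductions $\bar V$ and $\bar W$ of $V$ and $W$ are
simple. It therefore suffices to construct a canonical link over $k$ which is given
by $u\otimes(\Br_D(u)^{-1})^{\mathsf t}$ on $R$.

By Puig's theorem \cite[\S50]{The95}, the summands of $e\bar V$ with vertex $D$, as
a $kD$-module, are $\theta(1)$ copies of one endo-permutation module $Y$. Their
multiplicity space $\Hom_D(Y,e\bar V)/\mathrm{rad}$ is thus the simple
$kC_G(D)$-module $e\bar W$. Since $D$ is abelian, Dade's classification
\cite{Dad78} shows that $Y=k\otimes Y_0$ for an $\FF_2D$-module $Y_0$.

Let $a\in\Aut(G)$ fix $(D,e)$, and let $T$ intertwine $a$ on $\bar V$. The module
$Y$ is $a$-stable, hence so is $Y_0$ by the Noether--Deuring theorem. An
intertwiner $T_0$ on $Y_0$ is unique modulo the radical, because
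$\FF_2^\times=1$. So $\phi\mapsto T\phi T_0^{-1}$ is a well-defined intertwiner on
$e\bar W$. It induces an intertwiner $T'$ on $\bar W$, and
$T\otimes(T'^{-1})^{\mathsf t}$ depends only on $a$. This assignment is
multiplicative and commutes with automorphisms and with $\cH$. If $a$ centralizes
$D$ we may take $T_0=1$. This gives the required values on $R$ and on conjugation by
elements of $N_G(D,e)=C_G(D)$.
\end{proof}

\begin{lem}\label{lem:dih}
A block with cyclic, Klein four or dihedral defect group is matched.
\end{lem}

\begin{proof}
We may assume that $B$ is not nilpotent, and we extend $k$ to its algebraic closure.
The group $(\Aut(G)\times\cH)_B$ acts on $kGB$ by ring automorphisms.

Let $|D|=4$. Then $X=1$, and $B$ has the source algebra of $\fA_4$ or of the
principal block of $\fA_5$ \cite{CEKL11}. In both cases the Green correspondents of
the three simple $b$-modules have distinct simple heads. This gives an equivariant
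bijection $\IBr(b)\to\IBr(B)$. The decomposition matrices show that, for both $b$
and $B$, the set of ordinary characters is equivariantly isomorphic to the set of
Brauer characters together with a fixed point.

Let $|D|\ge8$. Then $\Irr_0(b)$ is identified with $\Lin(D)$. We use Erdmann's
classification and the tables in \cite{Erd90}. If $B$ has two simple modules, then
$|X|=2$. Both orbits on $\Lin(D)$ are fixed, as one of them is $X$. Both orbits on
$\Irr_0(B)$ are fixed, as exactly one of them reduces irreducibly modulo $2$.

If $B$ has three simple modules, then $X=1$ and the basic algebra is
$D(3\mathcal A)_1$, $D(3\mathcal B)_1$ or $D(3\mathcal K)$. These are Brauer graph
algebras. Each graph has two faces, which correspond to the two $3$-tubes of the
stable Auslander--Reiten quiver. The second graph has no non-trivial symmetry. Each
of the others has exactly one, which swaps the faces and induces a transposition on
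$\Irr_0(B)$. Under Green correspondence the two tubes correspond to the two classes
of Klein four Brauer pairs of $B$ \cite[V.4]{Erd90}. So an element acts on
$\Irr_0(B)$ as that transposition if it swaps these classes, and trivially
otherwise. The same description holds for its action on $\Lin(D)$.
\end{proof}

\section{On groups of Lie type in odd characteristic}\label{sec:lie}

Let $\bG_0$ be a simple simply connected algebraic group in odd characteristic with
a Frobenius endomorphism $F$. We suppose that $G_0=\bG_0^F$ is the universal
covering group of a simple group $S$, and that all smaller simple groups satisfy
iAMN. Our aim is to show that all blocks of $G_0$ are good. Background on
characters and blocks of these groups can be found in \cite{GM20,CE04}.

In types $A$ and $E_6$, let $\bG$ be the central product of $\bG_0$ with a
one-dimensional torus over the odd part of $Z(\bG_0)$. In the other types let
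$\bG=\bG_0$. Then $Z(\bG)/Z^\circ(\bG)$ is a $2$-group, so semisimple elements of
odd order in the dual group $\bG^*$ have connected centralizers. We have
$$G=\bG^F=G_1\times O_2(Z^\circ(\bG)^F),$$
where $G_1/G_0$ is cyclic of odd order with dual $\Lambda$. Fix a regular embedding
$\bG\le\tilde\bG$ to which the group $E$ of field and graph automorphisms extends.
Let $\tilde G_2/G_0$ be the Sylow $2$-subgroup of $\tilde G/G_0$, where
$\tilde G=\tilde\bG^F$. Then $\tilde G=G_1\tilde G_2Z(\tilde G)$. For an $F$-stable
Levi subgroup $\bM$ of $\bG$ we write $M=\bM^F$ and
$\tilde M=(\bM Z(\tilde\bG))^F$.

Let $\iota$ be the central element of $E$ that induces $-w_0$ on the root system.
It inverts $G/G_0$. By the Lang--Steinberg theorem, each $F$-stable maximal torus
$\bT$ is inverted by an element of $\iota G$. Hence $\iota$ sends
$R_\bT^\bG(\vartheta)$ to $R_\bT^\bG(\vartheta^{-1})$. Let $\tau$ be the product of
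$\iota$ with complex conjugation; it fixes all Deligne--Lusztig characters. We call
a character or block \emph{$\tau$-real} if it is fixed by some element of
$\tau\tilde G_2$. Set
$$\Sigma=\Lambda\rtimes(\tilde GE\times\cH),\qquad
  \Sigma^+=\langle\Sigma,\tau\rangle .$$

\begin{lem}\label{lem:syl}
Let $\bM$ be connected reductive in odd characteristic with a Frobenius
endomorphism, and let $D\in\Syl_2(M)$. Then $N_M(D)/DC_M(D)$ is an elementary
abelian $3$-group. It is trivial if $Z(\bM)$ is connected.
\end{lem}

\begin{proof}
Modulo its centre, $M$ lies between a product of groups of Lie type $S_i$ and the
product of their groups $H_i$ of inner-diagonal automorphisms. It equals the latter
if $Z(\bM)$ is connected. An element of odd order normalizing $D$ centralizes it as
soon as it centralizes the corresponding Sylow $2$-subgroups $P_i$ of the $S_i$. By
\cite{CF64,Kon05}, the elements of odd order in $N_{H_i}(P_i)$ centralize $P_i$,
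unless $S_i=\operatorname{PSp}_{2m}(q)$ with $m\ge1$ and $q\equiv\pm3\pmod 8$. In
that case $N_{S_i}(P_i)/P_i$ is an elementary abelian $3$-group, and $H_i$ has
self-normalizing Sylow $2$-subgroups.
\end{proof}

\begin{prop}\label{prop:levi}
Let $B$ be a block of $G$ in $\cE_2(G,s)$, where $s$ is non-central of odd order.
There are a proper $F$-stable Levi subgroup $\bM$ with $s\in Z(\bM^*)$, a block $c$
in $\cE_2(M,s)$, and maximal Brauer pairs $(D,e_c)$ of $c$ and $(D,e)$ of $B$, with
the following properties. Here $\Sigma_M^+$ is the stabilizer of $(\bM,D,e_c)$ in
$\Sigma^+$.
\begin{enumerate}[\rm(a)]
\item The stabilizer of $(D,e)$ in $\Sigma^+$ is $C_G(D)\Sigma^+_M$, and
 $N_G(D,e)=C_G(D)N_M(D,e_c)$.
\item We have $X_B\le X_c$, and there is an $X_B\rtimes\Sigma_M^+$-equivariant
 bijection $\Irr_0(c)\to\Irr_0(B)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\bC=C_{\bG^*}(s)$ and $C=\bC^F$.
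\medskip

\noindent\textit{Step 1: Reduction to isolated elements.}
Let $\bL$ be dual to the smallest Levi subgroup of $\bG^*$ containing $\bC$. By
\cite[Thm~7.7]{BDR17}, Lusztig induction gives a splendid Rickard equivalence
between a block of $L$ and $B$, and the two blocks have the same defect group and
fusion system. The induced bijection $\pm R_\bL^\bG$ on characters is part of an
isotypy, so it commutes with the $*$-construction. Brauer pairs at a $2$-subgroup
$Q$ correspond by Lusztig induction from $C^\circ_\bL(Q)$ to $C^\circ_\bG(Q)$, the
component groups being $2$-groups. In odd characteristic Lusztig induction does not
depend on a parabolic subgroup \cite{BM11}, so these correspondences commute with
$\Sigma^+$.

If $\bC$ is a Levi subgroup, we take $\bM=\bL$ and are done. Otherwise it suffices
to prove the statement inside $\bL$, and we write $\bG$ for $\bL$. The possible
types are
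$$\begin{array}{c|cccccc}
\bG&G_2&F_4&E_6&E_6A_1&E_7&E_8\\ \hline
\bC&A_2&A_2^2&A_2^3&A_2^3A_1&A_5A_2&A_8,\ A_4^2,\ E_6A_2 .
\end{array}$$
By \cite[\S\S3--6]{KM13}, $\cE_2(G,s)$ is a single block, except that there are two
further blocks of smaller defect when $\bC$ has type $E_6A_2$. (For
$[\bG,\bG]\ne\bG$, the blocks of $[\bG,\bG]^F$ in this series are $G$-conjugate. So
the blocks of $G$ in $\cE_2(G,s)$ are twists of each other by linear characters,
and each contains the semisimple character of $\cE(G,s)$.) Until Step~5, $B$ is the
block of largest defect.
\medskip

\noindent\textit{Step 2: The subgroup $\bM$.}
Let $P^*\in\Syl_2(C)$ and $\bM^*=C_\bC(C^\circ_\bC(P^*))$. The structure of the
Sylow $2$-subgroups in types $A$ and $E_6$, for which see \cite{CF64,Kon05,Mal19},
gives the following.
\begin{enumerate}[\rm(i)]
\item $\bM^*$ is the Levi subgroup of $\bC$ obtained by replacing the components
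 $A_2$, $A_4$, $A_5$, $A_8$, $E_6$ by $A_1$, $A_3$, $A_3A_1$, $A_7$, $D_5$. It is
 self-normalizing in $\bC$ and contains $N_C(P^*)$.
\item $Z(P^*)=Z(\bM^*)^F_2$, and this group has centralizer $\bM^*$ in $\bC$. The
 centralizer in $\bC$ of any of its elements is a Levi subgroup obtained by making
 some of the replacements in (i).
\end{enumerate}
The first sentence of (ii) holds equally in the group dual to $\bC$. The root
system of $\bM^*$ has fundamental group of $2$-power order, so
$Z(\bM^*)/Z^\circ(\bM^*)$ is a $2$-group and $s\in Z^\circ(\bM^*)$. Therefore
$\bM^*=C_{\bG^*}(Z^\circ(\bM^*))$ is a Levi subgroup of $\bG^*$. Let $\bM$ be dual
to it, let $\hat s\in\Lin(M)$ correspond to $s$, let $c$ be the block of $\hat s$,
and let $D\in\Syl_2(M)$. The pair $(\bM,\hat s)$ is determined by $B$ up to
$G$-conjugacy, and $N_G(\bM,\hat s)=M$ by (i).
\medskip

\noindent\textit{Step 3: Proof of\/ {\rm(a)}.}
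Let $Z=Z(D)=Z(\bM)^F_2$, and let $\bH=C_\bG^\circ(Z)$ and $H=\bH^F$. By the dual form
of (ii), an element of the Weyl group that fixes $s$ and centralizes $Z$ lies in the
Weyl group of $\bM$. So $C_{\bH^*}(s)=\bM^*$, and the argument of Step~1 applies to
$\bM\le\bH$. It gives a block $c'$ of $H$ with the defect group and fusion system of
$c$. The stabilizer of $c'$ in $N_G(Z)$ fixes the $H$-class of $(\bM,\hat s)$, so it
equals $H$. By the Fong--Reynolds theorem, $c'$ induces to a block of $N_G(Z)$ with
the same defect group and fusion system. As $N_G(D)\le N_G(Z)$, this corresponds to
a block of $G$ with the same maximal Brauer pair $(D,e)$. That block lies in
$\cE_2(G,s)$ by \cite[Thm~3.2]{BM89}, and it has defect group of order $|P^*|$, so it
is $B$. Each step commutes with $\Sigma^+$, and (a) follows.
\medskip

\noindent\textit{Step 4: Proof of\/ {\rm(b)}.}
By (i), (ii) and Burnside's fusion lemma, distinct elements of $Z(P^*)$ are not
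$C$-conjugate. So Jordan decomposition and the degree formula label $\Irr_0(B)$ by
the pairs $(z,\rho)$, where $z\in Z(P^*)$ and $\rho$ is a unipotent character of odd
degree of $C_C(z)$. Likewise $\Irr_0(c)$ is labelled by the pairs $(z,\rho')$, where
$\rho'$ is a unipotent character of odd degree of $M^*$. These characters are
determined by their multiplicities in Deligne--Lusztig characters
\cite[\S4.5]{GM20}, so both labellings are equivariant.

A component in (i) has as many unipotent characters of odd degree as its
replacement. Indeed, the adjoint group of that type and its Levi subgroup have a
common Sylow $2$-normalizer, hence equally many characters of odd degree, and the
labels with $z\ne1$ contribute equally. Fix a bijection between the two sets for
each rational type. Unipotent characters in types $A$, $D_5$ and $E_6$ are fixed by
graph and field automorphisms. We thus obtain a bijection
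$\Irr_0(c)\to\Irr_0(B)$ which commutes with $\Sigma_M^+$ and with multiplication by
linear characters of $G$ of $2$-power order.

The characters in $\Irr_0(B)$ of the same degree as the one labelled $(1,1)$ are
those labelled $(z,1)$ with $z\in Z(\bC)$. Such a $z$ is central in $\bG^*$, since
the root lattice of $\bC$ has odd index in that of $\bG^*$. So these characters are
twists of one another by linear characters of $G$ of $2$-power order. As $X_B$ acts
freely and preserves degrees, it consists of the restrictions of those linear
characters. This proves (b).
\medskip

\noindent\textit{Step 5: The two further blocks for $E_6A_2$.}
Here we replace only the component $A_2$, so that $\bM$ has type $E_6A_1$. The
factor of type $E_6$ has two non-real cuspidal unipotent characters. They are
complex conjugate and of $2$-defect zero. Multiplied by $\hat s$, they define two
blocks $c$ of $M$, with defect group $D$ isomorphic to a Sylow $2$-subgroup of the
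factor $A_2$. The argument of Step~3 turns them into two distinct blocks of $G$,
swapped by $\tau$, and proves (a). These are the two further blocks. Let $B$ be one
of them.

No character of $B$ is fixed by $\tau$, so none is determined by its multiplicities
in Deligne--Lusztig characters. Hence its label involves one of the two cuspidal
characters. For a character of height zero, the remaining part of the label is a
pair $(z,\rho)$ for the factor $A_2$, as in Step~4. The two characters with given
$(z,\rho)$ cannot both lie in $B$, as $\tau$ permutes them. By (a) and
Theorem~\ref{thm:known}(a) we have $|\Irr_0(B)|=|D/D'|=|\Irr_0(c)|$, which is the
number of pairs. So $\Irr_0(B)$ is labelled by these pairs, and we finish as in
Step~4.
\end{proof}

In Proposition~\ref{prop:levi}, $c$ is the product of $\hat s$ with a unipotent
block of $M$. We say that $B$ is \emph{of principal type} if that unipotent block is
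the principal block.

\begin{lem}\label{lem:real}
Let $\bM\le\bG$ be an $F$-stable Levi subgroup and $D\in\Syl_2(M)$. Let
$\iota_M\in\iota G$ invert an $F$-stable maximal torus of $\bM$, and let $\tau_M$ be
its product with complex conjugation. Suppose that there is a bijection
$$\Irr_0(B_0(M))\to\Irr_0(B_0(N_M(D)))$$
for the principal blocks which is equivariant under the stabilizer of $(\bM,D)$ in
$\tilde GE\times\cH$. Then $\tau_M$ fixes every $\tilde M$-orbit in these two sets.
\end{lem}

\begin{proof}
Let $\si\in\cH$ invert the roots of unity of $2$-power order and square those of odd
order. Extend $\iota_M$ to an automorphism of $\bM Z(\tilde\bG)$ that commutes with
$F$ and inverts a maximal torus. Both $\tau_M$ and $\iota_M\si$ fix the
Deligne--Lusztig characters of $\tilde M$ attached to characters of tori of
$2$-power order.

Let $\tilde\chi\in\Irr(B_0(\tilde M))$ lie over a character of odd degree of $M$. We
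claim that it is determined by its multiplicities in Deligne--Lusztig characters. By
\cite[\S4.5]{GM20} this can fail only if its Jordan correspondent belongs to a group
with an exceptional component, and then only in degrees divisible by $4$. But if
$\bG$ has such a subsystem, then
$\tilde\chi(1)_2\le|\tilde G:GZ(\tilde G)|\le2$.

So $\tau_M$ and $\iota_M\si$ fix every orbit in the first set. By equivariance,
$\iota_M\si$ fixes every orbit in the second. There $\si$ acts as complex
conjugation, by Lemma~\ref{lem:syl}.
\end{proof}

\begin{prop}\label{prop:ptype}
Let $B$ be of principal type. Then:
\begin{enumerate}[\rm(a)]
\item there is a $\Sigma_B$-equivariant bijection $\Irr_0(B)/X\to\Irr_0(b)/X$;
\item all characters in $\Irr_0(B)$ and $\Irr_0(b)$ are $\tau$-real;
\item the stabilizer $\Lambda_B$ fixes a character in $B$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:levi}(a), $B$ and $c$ have the same inertial quotient $I$,
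which is abelian by Lemma~\ref{lem:syl}. Let $c_D$ be the Brauer correspondent of
$c$. Multiplication by $\hat s$ identifies $\Irr(D/D'\rtimes I)$ with $\Irr_0(c_D)$.
By Theorem~\ref{thm:known}(a) and Proposition~\ref{prop:levi}(b), this set has
$|\Irr_0(b)|$ elements. It follows that $\theta$ extends to $N_G(D,e)$. Indeed, $b$
has at most $|I_\la|$ characters over each $\la\in\Lin(D)$, and equality for $\la=1$
means that $\theta$ extends.

Let $\tilde D\ge D$ be a Sylow $2$-subgroup of $\tilde M$. By Lemma~\ref{lem:syl} for
$\tilde M$ we have $C_I(\tilde D)=1$. So $\tilde D$ fixes exactly one extension
$\tilde\theta$ of $\theta$. It is the only extension fixed by $N_{\tilde M}(D)$, and
is therefore $\Sigma_M^+$-invariant. Now $\Irr_0(b)$ consists of the characters
induced from $\nu\cdot(\la*\tilde\theta)$ on $N_G(D,e)_\la$, for $\la\in\Lin(D)$ and
$\nu\in\Irr(I_\la)$. This gives an $X\rtimes\Sigma^+_M$-equivariant bijection
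$\Irr_0(c_D)\to\Irr_0(b)$. Consider
\begin{equation}\label{eq:chain}
\Irr_0(B)\longleftarrow\Irr_0(c)\longrightarrow\Irr_0(c_D)
 \longrightarrow\Irr_0(b).
\end{equation}
The middle map comes from Lemma~\ref{lem:twist}, which applies because
$|M:Z(M)|<|S|$. By the focal subgroup theorem, $X_c$ consists of restrictions of
linear characters of $M$. So all three maps commute with $X$, and (a) follows.

Lemma~\ref{lem:real} applies to $\bM$, again by Lemma~\ref{lem:twist}. Since $\tau_M$
and $\tilde M$ fix $\hat s$, and the outer maps in \eqref{eq:chain} commute with
$\Sigma_M^+$, we obtain (b). For (c), take the image of $\hat s$ in $\Irr_0(B)$.
\end{proof}

To descend to $G_0$ we use the following remark repeatedly.
\begin{enumerate}
\item[$(\dagger)$] Let a $2$-group $T$ act on an abelian group $Q$ of odd order, and
 compatibly on a transitive $Q$-set. Suppose that the elements outside some subgroup
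 of index two invert $Q$. Then exactly one point is fixed by at least one of those
 elements.
\end{enumerate}
Indeed, $T$ has a fixed point, and an element inverting $Q$ has at most one.

\begin{prop}\label{prop:descent}
If a block of $G$ satisfies {\rm(a)--(c)} of Proposition~\ref{prop:ptype}, then the
blocks of $G_0$ that it covers are good.
\end{prop}

\begin{proof}
Normalize the bijection, transport it to the $\Sigma$-orbit of the block, and
restrict to the characters trivial on $O_2(Z^\circ(\bG)^F)$. By
Theorem~\ref{thm:ppart}(a) we obtain a $\Sigma$-equivariant, block-preserving
bijection $\chi_1\mapsto\psi_1$ for $G_1$. Let $\Delta\le\Out(G_0)$ be the cyclic
group of odd order induced by $G_1$, and let $A$ be the image of $\tilde G_2E$. Then
$\Out(G_0)=\Delta\rtimes A$.
\medskip

\noindent\textit{Step 1: The bijection.}
By Clifford theory for a cyclic quotient, the $\Lambda$-orbits of the characters
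$\chi_1$ correspond to the $\Delta$-orbits of the characters of $G_0$ below them.
The orbit below $\chi_1$ has length $|\Lambda_{\chi_1}|$. The same holds for the
classes of pairs $(D,\psi)$ below $(D,\psi_1)$. So corresponding $\Delta$-orbits
have equal lengths and equal point stabilizers. By (b) and $(\dagger)$ they contain
unique $\tau$-real members $\chi$ and $\psi$. We send $\chi^d$ to $\psi^d$ for
$d\in\Delta$.

The group $A\times\cH$ preserves $\tau$-reality, so this bijection is equivariant.
For the same reason $\Gamma=\Delta_\chi\rtimes(A\times\cH)_\chi$. The block $B'$ of
$\chi$ and the block induced from that of $\psi$ are $\Delta$-conjugate and
$\tau$-real, so they coincide by $(\dagger)$. Central characters are preserved. It
remains to check the hypotheses of Lemma~\ref{lem:glue} for the $\tau$-real pair
$(\chi,\psi)$.
\medskip

\noindent\textit{Step 2: A Sylow $2$-subgroup.}
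Let $J\in\Syl_2(A_\chi)$. It fixes some $\chi_1$ above $\chi$, as their number is
odd, and hence it fixes $\psi_1$. Since $\chi$ and $\psi$ occur with multiplicity
one, the canonical link for $(\chi_1,\psi_1)$ restricts to a link on $J$ for
$(\chi,\psi)$. Any other choice of $\chi_1$ differs by a $J$-invariant character in
$\Lambda$, and gives the same link by Theorem~\ref{thm:ppart}(b). So the link is
fixed by the normalizer of $J$ in $(A\times\cH)_\chi$, and it is stable.
\medskip

\noindent\textit{Step 3: The subgroup $\Delta_\chi$.}
The Clifford correspondents of $\chi_1$ and $\psi_1$ extend $\chi$ and $\psi$, and
they have the same central character on $Z(G_1)$. So they define a link on
$\Delta_\chi$. It does not depend on $\chi_1$, hence it is $\Gamma$-invariant.

Let $B_1$ be the block of $\chi_1$, and let $Y\le G_1$ be the common kernel of
$\Lambda_{B_1}$. Then $Y$ fixes $\chi$, and $B_1\in\cO Y$. The twists of $B_1B'$ are
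$|Y:G_0|$ orthogonal central idempotents of $\cO YB'$, so $B_1B'$ is a block of $Y$.
Thus the two extensions, restricted to $Y$ and $N_Y(D)$, lie in corresponding
blocks. This persists modulo a central subgroup. By (c), some character of $B'$ has
stabilizer $Y$ in $G_1$. As $R$ fixes all characters of $B'$, the group
$R\cap\Delta$ is induced by $Y$. (For elements of $\Delta$, which have odd order and
centralize $Z(G_0)$, it is immaterial whether $R$ is formed in $G_0$ or in a central
quotient.) By Lemma~\ref{lem:H}(b) we have a block link.
\medskip

\noindent\textit{Step 4: A Hall $2'$-subgroup.}
Let $H/G_0$ be a Hall $2'$-subgroup of $(\tilde G_2E)_\chi/G_0$. It embeds into $E$,
so it is abelian, and it maps isomorphically onto a Hall $2'$-subgroup $J'$ of
$A_\chi$. Let $T$ be the group of those elements of the $2$-group
$\langle\tau,\tilde G_2\rangle/G_0$ that centralize $H/G_0$ and normalize
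$Z_0=Z(G_0)\cap\ker\chi$. Let $T^-$ be the subset of $T$ coming from
$\tau\tilde G_2$. By coprime action, each of $\chi$ and $\psi$ is fixed by some
element of $T^-$.

These elements invert $H^2(H/G_0,\mathbb C^\times)$ and $\Irr(H/G_0)$. Hence $\chi$
extends to $H$ and $\psi$ extends to $N_H(D)$. By $(\dagger)$, each has exactly one
extension fixed by an element of $T^-$. Likewise exactly one block of $H/Z_0$ above
the block of $\chi$ is fixed by an element of $T^-$. Block induction commutes with
complex conjugation, so the two extensions lie in corresponding blocks modulo $Z_0$.
By Lemma~\ref{lem:H}(b) they define a block link on $J'$.

The link on $\Delta_\chi$ is $J'$-invariant, so the two links combine to a link on
$\Delta_\chi\rtimes J'$. It is determined by $H$, so it is stable by the Frattini
argument. An element of $T^-$ fixing $\chi$ normalizes $R$, inverts $\Delta$ and
centralizes $J'$. Therefore $R\cap\Delta_\chi J'=(R\cap\Delta)(R\cap J')$, and the
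combined link is a block link. This proves (H).
\end{proof}

\begin{thm}\label{thm:lie}
All $2$-blocks of $G_0$ are good.
\end{thm}

\begin{proof}
Blocks of principal type are covered by Propositions~\ref{prop:ptype}
and~\ref{prop:descent}. For the others we use the description of unipotent
$2$-blocks in \cite[Thm~21.14]{CE04} and \cite{Eng00}. For a simple algebraic group,
a non-principal unipotent $2$-block has central defect, or it is one of two complex
conjugate blocks in type $E_7$ or $E_8$. These two are attached to the non-real
cuspidal unipotent characters $\rho,\bar\rho$ of a Levi subgroup $\bL$ of type
$E_6$. Their defect group $D$ is an extension of $Z=Z(\bL)_2^F$ by a Sylow
$2$-subgroup of the relative Weyl group. Moreover $C_G(Z)=L$, and the Brauer pair at
$Z$ is the block of $\rho$ or $\bar\rho$. In classical types, including
${}^3D_4$, the principal block is the only unipotent block.
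\medskip

\noindent\textit{Case 1: Non-unipotent blocks not of principal type.}
Here $G=G_0$ has type $E_7$ or $E_8$, and $\bM$ has type $E_6$, $E_6A_1$ or $E_7$.
In the first case $c$ has central defect, so $B$ is nilpotent with abelian defect
group, and Lemma~\ref{lem:nil} applies.

In the other cases $Z(\bM)^F_2$ is cyclic and $D/Z(\bM)^F_2$ is dihedral of order at
least $8$. By Proposition~\ref{prop:levi}(a), every automorphism of odd order fixing
$(D,e)$ centralizes $D$. So the inertial quotients are trivial, and (H) holds by
Lemma~\ref{lem:H}(c) and (a). Both $\Irr_0(b)$ and $\Irr_0(c_D)$ are identified with
$\Lin(D)$. The characters of smallest degree in $c$ have height zero, and they are
the twists of one character by the linear characters of $M$ of $2$-power order. So
$X_c$ consists of restrictions of linear characters of $M$. Now \eqref{eq:chain}
shows that $B$ is matched, and Corollary~\ref{cor:matched} applies.
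\medskip

\noindent\textit{Case 2: The two unipotent blocks in type $E_7$.}
The group $Z$ is cyclic and inverted by $D$, and $D/Z(G)$ is dihedral or a Klein
four group. So $B$ is matched by Lemma~\ref{lem:dih} and
Corollary~\ref{cor:matched}(a). If $|D/Z(G)|>4$, then (H) follows as in Case~1.

Otherwise the dominated block of $S$ has four characters, two of which are unipotent
of different degrees. So its inertial quotient has order $3$, and an outer
automorphism of odd order fixes all four characters. Such an outer automorphism has
a representative of odd order that fixes $e$ and centralizes $D$. By
Theorem~\ref{thm:known}(a) it fixes the three extensions of $\theta$. Hence
Lemma~\ref{lem:H}(c) and (a) give (H).
\medskip

\noindent\textit{Case 3: The two unipotent blocks in type $E_8$.}
Here $Z$ is homocyclic of rank $2$ and exponent at least $4$, and $D/Z$ acts on it as
$\{\pm1,\pm w\}$, where $w$ swaps a basis. Then $Z$ is the only abelian subgroup of
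$D$ of its order, and $\Aut(D)$ is a $2$-group. So (H) holds as in Case~1, and
$\Irr_0(b)$ is identified with $\Lin(D)$. We have $Z^2\le D'$, and the square of a
lift of $\pm w$ lies in $C_Z(\pm w)=[Z,\mp w]$. Thus $D/D'$ is elementary abelian.
The group $\cH_B$ fixes $\rho$, hence $e$, and so it acts trivially on $\Irr_0(b)$.

The characters in $\Irr_0(B)$ are unipotent or lie in the series of an involution
with centralizer of type $E_7A_1$; see \cite{Eng00,Ruh25}. Each shares its
multiplicities in Deligne--Lusztig characters only with its complex conjugate, which
is not in $B$. So the stabilizer $\Out(G)\times\cH_B$ of $B$ acts trivially on
$\Irr_0(B)$. By Theorem~\ref{thm:known}(a), $\Out(G)$ also acts trivially on
$\Irr_0(b)$, and the two sets have the same size. Hence $B$ is matched, and so good.
\medskip

\noindent\textit{Case 4: The principal block.}
All other blocks are now known to be good. Cancel their height zero characters from
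the isomorphism of $\Out(G_0)\times\cH$-sets in Lemma~\ref{lem:max}. This leaves an
equivariant bijection for the principal block of $G_0$. The characters in $\Lambda$
lie in distinct series $\cE_2(G,s)$, hence in distinct blocks, so
$G_1=G_0C_{G_1}(P)$ for $P\in\Syl_2(G_0)$. By the Alperin--Dade theorem (see
\cite[\S2]{MMV}), restriction identifies the characters in the principal blocks of
$G_1$ and $G_0$, and likewise for their Sylow normalizers. So the principal block of
$G$ satisfies (a) and (c) of Proposition~\ref{prop:ptype}. It satisfies (b) by
Lemma~\ref{lem:real} with $\bM=\bG$. Now apply Proposition~\ref{prop:descent}.
\end{proof}

\section{On the remaining simple groups and Theorem A}\label{sec:final}

We first consider the blocks of non-maximal defect of the alternating groups and of
finitely many other groups.

\begin{prop}\label{prop:alt}
Every non-principal $2$-block of $\fA_n$ is matched.
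\end{prop}

\begin{proof}
We use the description of blocks and heights in \cite{Ols93}. Let $B$ have weight $w$
and $2$-core $\gamma$. By Lemma~\ref{lem:dih} we may assume that $w\ge3$. Then
$m=|\gamma|\ge3$ and $D\in\Syl_2(\fA_{2w})$. We have $X=1$, because $\cF$ contains
the fusion system of $\fA_{2w}$. Let $\gamma^\pm\in\Irr(\fA_m)$ be the two characters
labelled by $\gamma$. The set $\Irr_0(b)$ consists of the characters induced from
$\la\times\gamma^+$ on $D\times\fA_m$, for $\la\in\Lin(D)$. So
$\fS_n/\fA_n\times\cH$ acts on it through its action on $\{\gamma^\pm\}$. We show
that the same is true for $\Irr_0(B)$. The bijection of Theorem~\ref{thm:known}(a)
is then equivariant.

Only the pairs $\pi^\pm$ labelled by self-conjugate partitions $\pi$ can be moved.
They have height zero exactly when $\pi$ has height one in $\fS_n$. The $2$-quotient
of $\pi$ consists of two conjugate partitions, so this forces
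$4\nmid\binom{w}{w/2}$. Thus $w$ is a power of $2$, and $4\mid w$. The field of
$\pi^\pm$ is $\QQ(\sqrt{h})$, where $h\equiv1\pmod4$ is, up to sign, the product of
the diagonal hook lengths. The action of $\cH$ on $\sqrt h$ depends only on the
Jacobi symbol $(\frac{2}{|h|})$. We reach $\gamma$ from $\pi$ in $w/2$ steps, each of
which lowers a diagonal hook length by $4$ or removes the lengths $1$ and $3$. Each
step changes the symbol, and $w/2$ is even. So $\cH$ acts in the same way on
$\{\pi^\pm\}$ and $\{\gamma^\pm\}$.
\end{proof}

\begin{prop}\label{prop:spor}
Let $G$ be quasi-simple with centre of odd order. Suppose that $G/Z(G)$ is sporadic
or one of ${}^2F_4(2)'$, $\fA_6$, $\fA_7$, $\operatorname{PSU}_4(3)$,
$\Omega_7(3)$, $G_2(3)$. Then every $2$-block of $G$ of non-maximal defect is
matched.
\end{prop}

\begin{proof}
We use the tables in \cite{Atlas}, together with \cite{Lan78} and
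\cite[\S5.7]{Mac22}. The defect groups are cyclic, Klein four or dihedral, so that
Lemma~\ref{lem:dih} applies, except for one block in each of $HN$, $M$, $Co_3$ and
$Ly$. In these four blocks some degree occurs only once in $\Irr_0(B)$, so $X=1$.

For $HN$ and $M$, the group $D$ is semidihedral of order $16$, and its automorphisms
act trivially on $\Lin(D)$. The four height zero characters have distinct degrees.
So both actions are trivial.

For $Co_3$ we have $|D|=8$ and $N=\fS_3\times(2^3{:}7{:}3)$. The set $\Irr_0(b)$
consists of two rational characters, one pair with field $\QQ(\sqrt{-7})$ and two
pairs with field $\QQ(\sqrt{-3})$. The set $\Irr_0(B)$ consists of four rational
characters and two pairs with field $\QQ(\sqrt{-11})$.

For $Ly$, the group $D$ is a Sylow $2$-subgroup of $2.\fA_8$ and
$N=(3\times D).2$. The outer elements invert the factor of order $3$ and fix four of
the eight linear characters of $D$, all of which are rational. So $\Irr_0(b)$
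consists of four rational characters and two pairs with field $\QQ(\sqrt{-3})$. The
set $\Irr_0(B)$ consists of four rational characters and two pairs with fields
$\QQ(\sqrt{-11})$ and $\QQ(\sqrt{21})$.

Now $\cH$ fixes $\sqrt{-7}$, and it acts by the same sign on $\sqrt{-3}$,
$\sqrt{-11}$ and $\sqrt{21}$, since these radicands are congruent to $5$ modulo $8$.
As $\Out(G)=1$ for $Co_3$ and $Ly$, both blocks are matched.
\end{proof}

\begin{thm}\label{thm:main}
Every non-abelian finite simple group satisfies iAMN for the prime~$2$.
\end{thm}

\begin{proof}
Let $S$ be a counterexample of minimal order, let $G$ be its universal covering
group and let $P\in\Syl_2(G)$. By Lemma~\ref{lem:iAMN} it suffices to show that all
blocks of $G$ are good. In view of Theorem~\ref{thm:lie}, $S$ is a Ree group
${}^2G_2(q)$, an alternating group, a group listed in
Proposition~\ref{prop:spor}, or a group of Lie type in characteristic $2$.

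Let $S={}^2G_2(q)$, for which we refer to \cite{War66}. Its non-principal blocks are
nilpotent with abelian defect groups, so they are good by Lemma~\ref{lem:nil}. The
principal block is the only block of maximal defect and has $X=1$, so it is matched
by Lemma~\ref{lem:max}. The field automorphisms have odd order and centralize a Sylow
$2$-subgroup. Hence this block is good by Lemma~\ref{lem:H} and
Corollary~\ref{cor:matched}.

In the other cases, no non-trivial automorphism of $S$ of odd order centralizes a
Sylow $2$-subgroup; see \cite{Kon05} and \cite[Cor.~3.1.4]{GLS}. So the blocks of
maximal defect of $G$ and of $N_G(P)$ are determined by the characters of
$Z(G)_{2'}$, and $R$ is a $2$-group. These blocks are therefore good by
Lemma~\ref{lem:max}. If $S$ is alternating or listed in
Proposition~\ref{prop:spor}, then $\Out(S)$ is a $2$-group and (H) is vacuous. The
remaining blocks are then good by Propositions~\ref{prop:alt} and~\ref{prop:spor}
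and Corollary~\ref{cor:matched}. For the other groups in characteristic $2$, the
remaining blocks have central defect \cite[Thm~6.18]{CE04}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Combine Theorems~\ref{thm:main} and~\ref{thm:chen}.
\end{proof}

\begin{proof}[Proof of Corollary B]
The level of a character is determined by its stabilizer in the subgroup of $\cH$
that fixes all roots of unity of odd order. This subgroup fixes every block and acts
through a $2$-group. The first claim thus follows from Theorem~A.

Let $\psi\in\Irr_0(b)$. It is induced from $\la*\eta$, where $\la\in\Lin(D)$ and
$\eta$ is a character of defect zero of $N_G(D,e)_\la/D$. In particular $\eta$ is
$2$-rational. So an element $\si$ of our subgroup fixes $\psi$ if it fixes $\la$.
Conversely, if $\si$ fixes $\psi$, then it permutes the odd number of
$N_G(D,e)$-conjugates of $\la$, and hence fixes $\la$. Thus $\psi$ and $\la$ have the
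same level. This level is $0$ if $\la^2=1$, and it is $\beta$ if $\la$ has order
$2^\beta\ge4$. Every $\la\in\Lin(D)$ occurs, and the second claim follows.
\end{proof}

\begin{thebibliography}{CEKL11}

\bibitem[ALR01]{ALR01} J.~L. Alperin, M. Linckelmann, R. Rouquier, Source algebras
and source modules. \emph{J. Algebra} \textbf{239} (2001).

\bibitem[BDR17]{BDR17} C. Bonnaf\'e, J.-F. Dat, R. Rouquier, Derived categories and
Deligne--Lusztig varieties II. \emph{Ann. of Math.} \textbf{185} (2017).

\bibitem[BoM11]{BM11} C. Bonnaf\'e, J. Michel, Computational proof of the Mackey
formula for $q>2$. \emph{J. Algebra} \textbf{327} (2011).

\bibitem[BrM89]{BM89} M. Brou\'e, J. Michel, Blocs et s\'eries de Lusztig dans un
groupe r\'eductif fini. \emph{J. reine angew. Math.} \textbf{395} (1989).

\bibitem[BP80a]{BP80a} M. Brou\'e, L. Puig, Characters and local structure in
$G$-algebras. \emph{J. Algebra} \textbf{63} (1980).

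\bibitem[BP80b]{BP80b} M. Brou\'e, L. Puig, A Frobenius theorem for blocks.
\emph{Invent. Math.} \textbf{56} (1980).

\bibitem[BN21]{BN21} O. Brunat, R. Nath, The Navarro conjecture for the alternating
groups. \emph{Algebra Number Theory} \textbf{15} (2021).

\bibitem[Cab87]{Cab87} M. Cabanes, Extensions of $p$-groups and construction of
characters. \emph{Comm. Algebra} \textbf{15} (1987).

\bibitem[CE04]{CE04} M. Cabanes, M. Enguehard, \emph{Representation Theory of Finite
Reductive Groups}. Cambridge University Press, 2004.

\bibitem[CF64]{CF64} R. Carter, P. Fong, The Sylow $2$-subgroups of the finite
classical groups. \emph{J. Algebra} \textbf{1} (1964).

\bibitem[Che26]{Che26} S. Chen, A reduction theorem for the Alperin--McKay--Navarro
conjecture. arXiv:2609.33507.

\bibitem[Atl85]{Atlas} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker,
R.~A. Wilson, \emph{Atlas of Finite Groups}. Oxford University Press, 1985.

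\bibitem[CEKL11]{CEKL11} D.~A. Craven, C.~W. Eaton, R. Kessar, M. Linckelmann, The
structure of blocks with a Klein four defect group. \emph{Math. Z.} \textbf{268}
(2011).

\bibitem[Dad73]{Dad73} E.~C. Dade, Block extensions. \emph{Illinois J. Math.}
\textbf{17} (1973).

\bibitem[Dad78]{Dad78} E.~C. Dade, Endo-permutation modules over $p$-groups, II.
\emph{Ann. of Math.} \textbf{108} (1978).

\bibitem[Eng00]{Eng00} M. Enguehard, Sur les $l$-blocs unipotents des groupes
r\'eductifs finis quand $l$ est mauvais. \emph{J. Algebra} \textbf{230} (2000).

\bibitem[Erd90]{Erd90} K. Erdmann, \emph{Blocks of Tame Representation Type and
Related Algebras}. Lecture Notes in Math. 1428, Springer, 1990.

\bibitem[GM20]{GM20} M. Geck, G. Malle, \emph{The Character Theory of Finite Groups
of Lie Type}. Cambridge University Press, 2020.

\bibitem[GLS98]{GLS} D. Gorenstein, R. Lyons, R. Solomon, \emph{The Classification
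of the Finite Simple Groups, Number 3}. American Mathematical Society, 1998.

\bibitem[Hua23]{Hua23} X. Huang, Descent of equivalences for blocks with Klein four
defect groups. \emph{J. Algebra} \textbf{614} (2023).

\bibitem[Hun24]{Hun24} N.~N. Hung, The continuity of $p$-rationality and a lower
bound for $p'$-degree irreducible characters of finite groups. \emph{Trans. Amer.
Math. Soc.} \textbf{377} (2024).

\bibitem[KM13]{KM13} R. Kessar, G. Malle, Quasi-isolated blocks and Brauer's height
zero conjecture. \emph{Ann. of Math.} \textbf{178} (2013).

\bibitem[KS08]{KS08} R. Kessar, R. Stancu, A reduction theorem for fusion systems of
blocks. \emph{J. Algebra} \textbf{319} (2008).

\bibitem[Kon05]{Kon05} A.~S. Kondrat'ev, Normalizers of the Sylow $2$-subgroups in
finite simple groups. \emph{Math. Notes} \textbf{78} (2005).

\bibitem[Lan78]{Lan78} P. Landrock, The non-principal $2$-blocks of sporadic simple
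groups. \emph{Comm. Algebra} \textbf{6} (1978).

\bibitem[Mac21]{Mac22} N. Macgregor, Morita equivalence classes of tame blocks of
finite groups. arXiv:2106.13056.

\bibitem[Mal19]{Mal19} G. Malle, The Navarro--Tiep Galois conjecture for $p=2$.
\emph{Arch. Math.} \textbf{112} (2019).

\bibitem[MMV24]{MMV} G. Malle, J.~M. Mart\'inez, C. Vallejo, The continuity of
$p$-rationality of characters and the principal block. arXiv preprint, December 2024.

\bibitem[Nav04]{Nav04} G. Navarro, The McKay conjecture and Galois automorphisms.
\emph{Ann. of Math.} \textbf{160} (2004).

\bibitem[NS14]{NS14} G. Navarro, B. Sp\"ath, On Brauer's height zero conjecture.
\emph{J. Eur. Math. Soc.} \textbf{16} (2014).

\bibitem[NSV20]{NSV20} G. Navarro, B. Sp\"ath, C. Vallejo, A reduction theorem for
the Galois--McKay conjecture. \emph{Trans. Amer. Math. Soc.} \textbf{373} (2020).

\bibitem[Ols93]{Ols93} J.~B. Olsson, \emph{Combinatorics and Representations of
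Finite Groups}. Universit\"at Essen, 1993.

\bibitem[Rag06]{Rag06} K. Ragnarsson, Classifying spectra of saturated fusion
systems. \emph{Algebr. Geom. Topol.} \textbf{6} (2006).

\bibitem[Rob08]{Rob08} G.~R. Robinson, On the focal defect group of a block,
characters of height zero, and lower defect group multiplicities. \emph{J. Algebra}
\textbf{320} (2008).

\bibitem[Ruh25]{Ruh25} L. Ruhstorfer, The Alperin--McKay and Brauer's height zero
conjecture for the prime $2$. \emph{Ann. of Math.} \textbf{201} (2025).

\bibitem[RSF25]{RSF25} L. Ruhstorfer, A.~A. Schaeffer Fry, The McKay--Navarro
conjecture for the prime $2$. \emph{Adv. Math.} (2025).

\bibitem[RSF26]{RSF26} L. Ruhstorfer, A.~A. Schaeffer Fry, Galois automorphisms and
blocks covering unipotent blocks. arXiv:2602.14902.

\bibitem[Th\'e95]{The95} J. Th\'evenaz, \emph{$G$-Algebras and Modular Representation
Theory}. Oxford University Press, 1995.

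\bibitem[Tur13]{Tur13} A. Turull, The strengthened Alperin--McKay conjecture for
$p$-solvable groups. \emph{J. Algebra} \textbf{394} (2013).

\bibitem[War66]{War66} H.~N. Ward, On Ree's series of simple groups. \emph{Trans.
Amer. Math. Soc.} \textbf{121} (1966).

\end{thebibliography}

\end{document}
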